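# Central polynomials of degree (1/4 + o(1))n² and degree bounds for matrix invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Formanek conjectured that, in characteristic 0, the least degree of a central polynomial for $n\times n$ matrices is $(n^2+3n-2)/2$. The best known construction has degree $(n-1)^2+4$. We disprove the conjecture by showing that central polynomials exist in degree $(\frac14+o(1))n^2$. The cause is a phase transition in the algebra of matrix invariants: above degree $n^2/4$, single traces span almost all multilinear invariants. We also lower Razmyslov's bound $n^2$ for the Nagata–Higman index, and for the degrees of generating matrix invariants, to $(4n^2+1)/5$.

## 1. Introduction

Let $F$ be a field of characteristic 0, and let $C_{n,d}$ be the algebra of invariants of $d$ matrices of size $n\times n$ under simultaneous conjugation. It is generated by traces of words, and its relations follow from the Cayley–Hamilton theorem [P, R2]. Explicit presentations are known in only a few cases, such as $C_{3,2}$ [ADS]. We study two old problems about what these relations imply for general $n$.

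**Central polynomials.** A noncommutative polynomial without constant term is *central* for $M_n(F)$ if its values are scalar matrices and are not all zero. Let $\operatorname{cen}(n)$ be the least degree of such a polynomial.

Formanek [F1] and Razmyslov [R1] proved that central polynomials exist. Formanek's has degree $n^2$. Formanek [F2] later conjectured that
$$\operatorname{cen}(n)=\tfrac12(n^2+3n-2).$$
This is true for $n\le3$ (see [DK]), and a central polynomial of the predicted degree 13 exists for $n=4$ [DP]. The best general upper bound is Drensky's $\operatorname{cen}(n)\le(n-1)^2+4$ for $n\ge3$ [D]. See [C] for the state of the problem in 2026.

**Theorem A.** *For every $\varepsilon>0$ and all sufficiently large $n$, the algebra $M_n(F)$ has a multilinear central polynomial with integer coefficients of degree at most $(\frac14+\varepsilon)n^2$. In particular, Formanek's conjecture is false for all large $n$.*

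Let $a_m$ be the dimension of the space of multilinear invariants of $m$ matrices of size $n\times n$. Let $a_m^{\rm st}$ be the dimension of the subspace spanned by the single traces $\operatorname{tr}(x_{i_1}\cdots x_{i_m})$. Thus $a_m^{\rm st}$ is the $(m-1)$-st codimension of the polynomial identities of $M_n(F)$. Regev [Re] proved that $a_m^{\rm st}/a_m\to1$ when $n$ is fixed and $m\to\infty$. We locate the degree at which this behaviour begins.

**Theorem B.** *Fix $\varepsilon>0$ and consider any sequence of pairs $(m,n)$ with $m\to\infty$. Then*
$$\frac{a_m^{\rm st}}{a_m}\longrightarrow\begin{cases}1&\text{if } m\ge(\frac14+\varepsilon)n^2,\\[2pt] 0&\text{if } m\le(\frac14-\varepsilon)n^2.\end{cases}$$

**Degrees of generators.** Let $N(n)$ be the least $m$ such that $x^n=0$ implies $x_1\cdots x_m=0$ in associative $F$-algebras. It is also the least degree bound for generators of $C_{n,d}$ that is valid for all $d$ (Procesi, Razmyslov, Formanek; see [DF]).

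Razmyslov [R2] proved $N(n)\le n^2$ in 1974. Kuzmin [K] proved $N(n)\ge n(n+1)/2$ and conjectured equality. The only general improvement of the upper bound that we know is Goel's recent $N(n)\le n^2-2$ for $n\ge3$ [G].

**Theorem C.** *Let $n\ge2$.*

1. *$N(n)\le(4n^2+1)/5$.*
2. *$C_{n,d}$ is generated in degree at most $\frac d{d+1}n^2$.*

For $d=2$ and $n=2,3,4$, part 2 gives $2,6,10$. These are the exact values (see [ADS, DS]).

The proof of Theorem A is a dimension count. It gives neither an explicit polynomial nor the first $n$ at which the conjecture fails. We do not prove a matching lower bound for $\operatorname{cen}(n)$, and Kuzmin's conjecture remains open.

To prove Theorem B, we express $a_m^{\rm st}$ as the rank of a positive semidefinite operator $A$. We show that $A$ asymptotically commutes, up to invertible factors, with the operators that delete short cycles from a permutation. This forces its kernel to be small. The proof of Theorem C, in Section 7, is independent of this argument.

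## 2. Preliminaries

All dimensions considered are ranks of integer matrices, so they do not depend on $F$. We work over $\mathbb R$ unless stated otherwise.

For a finite set $I$, give the group algebra $\mathbb R\mathfrak S_I$ the inner product in which the permutations are orthonormal. It is the orthogonal sum of blocks indexed by the partitions $\lambda\vdash|I|$. The block $\lambda$ has dimension $f_\lambda^2$, where $f_\lambda=\chi^\lambda(1)$. Write $\ell(\lambda)$ for the number of rows of $\lambda$.

Let $W_I$ be the sum of the blocks with $\ell(\lambda)\le n$. The orthogonal projection $Q$ onto $W_I$ is multiplication by a central idempotent $q_I$. By default $I=\{1,\dots,m\}$, and we then write $W_m$ and $q$.

For $\sigma\in\mathfrak S_m$, let $T_\sigma$ be the product of $\operatorname{tr}(x_{i_1}\cdots x_{i_p})$ over the cycles $(i_1\cdots i_p)$ of $\sigma$. We use the following known results.

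**(I)** [P, R2] The $T_\sigma$ span the multilinear invariants, and the kernel of $\sigma\mapsto T_\sigma$ is $W_m^\perp$. Hence $a_m=\dim W_m$.

**(II)** By the Robinson–Schensted correspondence, $b_k:=a_k/k!$ is the probability that a uniform permutation of $k$ letters has no increasing subsequence longer than $n$. Fix $\varepsilon>0$.

- If $k\to\infty$ and $k\le(\frac14-\varepsilon)n^2$, then $b_k\to1$ [LS, VK].
- There is $c>0$ such that $b_k\le e^{-ck}$ whenever $k$ is large and $k\ge(\frac14+\varepsilon)n^2$ ([LS]; [DZ, Theorem 1]).

Since $a_m^{\rm st}\le(m-1)!$, the second case of Theorem B follows at once from (II).

**Operators.** A function $\varphi$ of partitions acts on $W_I$ by the scalar $\varphi(\lambda)$ on the block $\lambda$. A function $u$ on $\mathfrak S_I$ acts diagonally on $\mathbb R\mathfrak S_I$, and we write $[u]=QuQ$ for its compression to $W_I$. Put
$$A=[\,m\cdot\mathbf 1_{\{m\text{-cycles}\}}].$$
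This operator is positive semidefinite, and $\operatorname{rank}A=a_m^{\rm st}$ by (I).

For maps between any Euclidean spaces we use the normalizations
$$\tau(X)=\operatorname{Tr}(X)/a_m,\qquad\|X\|^2=\tau(X^*X).$$
The diagonal entries of $Q$ all equal $q(1)=b_m$. So, for $\sigma$ uniform in $\mathfrak S_m$,
$$\tau([u])=\mathbb E\,u(\sigma),\qquad\|[u]\|^2\le\tau([u^2])=\mathbb E\,u(\sigma)^2.\tag{1}$$

**Characters.** Let $u_k(\sigma)$ be the number of $\sigma$-invariant $k$-subsets $S$, and let $e_k(\sigma)$ be the sum of $\operatorname{sgn}(\sigma|_S)$ over these subsets. Let $\chi_k$ be the irreducible character of shape $(m-k,1^k)$. The following identities are standard. In them $c$ runs over the cycles of $\sigma$, and the formula for $u_k$ assumes $k\le m/2$.
$$u_k=\sum_{j\le k}\chi^{(m-j,j)},\qquad \sum_k(-z)^ke_k(\sigma)=\prod_c(1-z^{|c|}),\qquad(-1)^k\chi_k=\sum_{j\le k}(-1)^je_j,$$
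$$\chi_{m-1-k}=\operatorname{sgn}\cdot\chi_k,\qquad m\cdot\mathbf 1_{\{m\text{-cycles}\}}=\sum_{k=0}^{m-1}(-1)^k\chi_k.$$

Write $\operatorname{fix}\sigma=u_1(\sigma)$. An invariant $k$-set that is not fixed pointwise is a union of at most $k-1$ cycles. Hence, for fixed $k$ and for $\chi=\chi_k$ or $\chi=\chi^{(m-k,k)}$,
$$\frac{\chi(\sigma)}{\chi(1)}=\binom{\operatorname{fix}\sigma}k\Big/\binom mk+O(1/m)\quad\text{uniformly in }\sigma.\tag{2}$$

## 3. Theorem B implies Theorem A

Fix $0<\varepsilon<\frac12$. Put $m=\lceil(\frac14+\varepsilon)n^2\rceil$ and $s=\lceil\varepsilon m\rceil$. Let $U_i$ be the span of the $T_\sigma$ with $\sigma(i)=i$. Its elements vanish when $\operatorname{tr}x_i=0$.

Under (I), the space $U_1+\dots+U_m$ corresponds to the image of $[\operatorname{fix}]$. By (1), $\tau([\operatorname{fix}])=1$ and $\|[\operatorname{fix}]\|^2\le2$. Cauchy–Schwarz therefore gives $\operatorname{rank}[\operatorname{fix}]\ge a_m/2$.

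By symmetry, the increments of $j\mapsto\dim(U_1+\dots+U_j)$ are nonincreasing. So
$$\dim(U_1+\dots+U_s)\ge\varepsilon a_m/2.$$
By Theorem B, for large $n$ this space meets the span of the single traces nontrivially. The same holds over $\mathbb Q$.

Write a nonzero element of the intersection as $\operatorname{tr}(g\,x_m)$, where $g(x_1,\dots,x_{m-1})$ is multilinear with integer coefficients. Then $g$ is not an identity of $M_n$, but it vanishes whenever $x_1,\dots,x_s$ are traceless.

Let $j\le s$ be least such that $g$ vanishes whenever $x_1,\dots,x_j$ are traceless. Replace $x_1,\dots,x_{j-1}$ by commutators of new variables. Commutators span the traceless matrices, so we obtain a multilinear non-identity $h$ of degree less than $m+s$. It vanishes whenever $x=x_j$ is traceless.

Suppressing the other variables, write $h(x)=\sum_i v_ixw_i$. Then $h(x)=\operatorname{tr}(x)\,c$, where $c=h(1)/n$ is not identically zero. We apply Razmyslov's transform [R1] and put $h^*(x)=\sum_i w_ixv_i$. For every matrix $y$,
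$$\operatorname{tr}(h^*(x)y)=\operatorname{tr}(x\,h(y))=\operatorname{tr}(xc)\operatorname{tr}(y).$$
Hence $h^*(x)=\operatorname{tr}(xc)\cdot1$, so $h^*$ is central. Its degree is less than $m+s$, and $\varepsilon$ was arbitrary. ∎

## 4. Second moments

In Sections 4–6 we fix a sequence of pairs $(m,n)$ with $m\to\infty$ and $m\ge(\frac14+\varepsilon)n^2$. Unlabelled limits are taken along this sequence. We write $(m)_k=m!/(m-k)!$.

### Deleting cycles

The Plancherel growth process adds a box to $\mu\vdash r$, producing $\lambda$ with probability $f_\lambda/((r+1)f_\mu)$. Its $k$-step transition probability is
$$P_k(\mu,\lambda)=\frac{f_\lambda f_{\lambda/\mu}}{(r+k)_k\,f_\mu},$$
where $f_{\lambda/\mu}$ counts standard skew tableaux. Define the survival probabilities
$$\phi_k(\mu)=\sum_{\ell(\lambda)\le n}P_k(\mu,\lambda),\qquad\theta=\phi_1.$$
Let $\lambda^0=\varnothing,\lambda^1,\dots,\lambda^m$ be this process conditioned on $\ell(\lambda^m)\le n$. Then
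$$\mathbb P(\lambda^{m-k}=\mu)=(m)_k\,f_\mu^2\,\phi_k(\mu)/a_m.\tag{3}$$

Let $\pi$ be a permutation of a $k$-subset $S=S(\pi)\subseteq I$. For $\xi\in W_I$, define $\partial_\pi\xi\in\mathbb R\mathfrak S_{I\setminus S}$ by $(\partial_\pi\xi)(\sigma)=\xi(\pi\sigma)$. By the branching rule, $\partial_\pi$ maps $W_I$ to $W_{I\setminus S}$. Its adjoint is $\partial_\pi^*\zeta=Q(\pi\zeta)$. We have
$$\partial_\pi^*\partial_\pi=[\mathbf 1_{\{\sigma|_S=\pi\}}],$$
and $\partial_\pi\partial_{\pi'}=\partial_{\pi\pi'}$ when the two domains are disjoint.

**Lemma 1.** *For a function $\varphi$ of partitions, $\partial_\pi\varphi\,\partial_\pi^*$ acts on the block $\mu$ by $\sum_{\ell(\lambda)\le n}P_k(\mu,\lambda)\varphi(\lambda)$. In particular, $\partial_\pi\partial_\pi^*=\phi_k$. Moreover, $\phi_k\le b_k$.*

*Proof.* The operator is multiplication by the restriction to $\mathfrak S_{I\setminus S}$ of the class function
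$$\frac1{|I|!}\sum_{\ell(\lambda)\le n}\varphi(\lambda)f_\lambda\chi^\lambda.$$
The branching rule gives the stated eigenvalue. It also gives $q_Iq_S=q_I$, so $q_I\le q_S$ as projections. Therefore, for $\zeta\in W_{I\setminus S}$,
$$\langle\zeta,\phi_k\zeta\rangle=\langle\zeta,q_I\zeta\rangle\le\langle\zeta,q_S\zeta\rangle=q_S(1)\langle\zeta,\zeta\rangle=b_k\langle\zeta,\zeta\rangle.\qquad∎$$

Since $\sum_\sigma q(\sigma)^2=q(1)$, there is a random permutation $\gamma$ with $\mathbb P(\gamma=\sigma)=q(\sigma)^2/q(1)$. Its law is invariant under conjugation. Put
$$v_k=\mathbb E\binom{\operatorname{fix}\gamma}k\Big/\binom mk.$$

**Lemma 2.** *For irreducible characters $\chi,\chi'$ we have $\tau([\chi][\chi'])=\delta_{\chi\chi'}\,\mathbb E\chi(\gamma)/\chi(1)$. Also $v_k=\mathbb E\,\phi_k(\lambda^{m-k})\le b_k$.*

*Proof.* Expanding the trace gives $\tau([u][u'])=\mathbb E\,u(\sigma\gamma)u'(\sigma)$, where $\sigma$ is uniform and independent of $\gamma$. The first claim follows from the orthogonality relations.

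The number $v_k$ is the probability that $\gamma\in\mathfrak S_{m-k}$. The restriction of $q$ to $\mathfrak S_{m-k}$ is the central element with eigenvalues $\phi_k(\mu)$. The sum of the squares of its coefficients is therefore $\sum_\mu f_\mu^2\phi_k(\mu)^2/(m-k)!$. Divide by $q(1)=a_m/m!$ and use (3). ∎

### Truncating $A$

Put $E_k=[e_k]$ and $H_k=(-1)^k[\chi_k]=\sum_{j\le k}(-1)^jE_j$. By Lemma 2, the $H_k$ are mutually orthogonal and $\|H_k\|\le1$. For fixed $L$, write $A=A_L+R_L+Z_L$, where
$$A_L=\sum_{k\le L}H_k,\qquad R_L=\sum_{L<k<m-1-L}H_k,\qquad Z_L=\sum_{k\ge m-1-L}H_k.$$

**Lemma 3.** *There is $\delta\in(0,1)$ such that $\mathbb P(\operatorname{fix}\gamma\ge(1-\delta)m)=o(1/m)$. Moreover,*
$$\lim_{L\to\infty}\limsup\|R_L\|=0.$$

*Proof.* By Lemma 2 and Markov's inequality,
$$\mathbb P(\operatorname{fix}\gamma\ge k)\le\binom mk b_k.\tag{4}$$
Take $k=\lceil(1-\delta)m\rceil$. For small $\delta$ we have $k\ge(\frac14+\frac\varepsilon2)n^2$, so $b_k\le e^{-ck}$ with $c$ independent of $\delta$. For small $\delta$ we also have $\binom mk\le e^{ck/2}$. This proves the first claim.

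Now suppose that $\operatorname{fix}\sigma\le(1-\delta)m$ and $1\le k\le(m-1)/2$. Put $\rho=k/(m-1-k)\le1$. We bound the polynomial
$$\sum_j\chi_j(\sigma)z^j=(1+z)^{-1}\prod_c\big(1-(-z)^{|c|}\big)$$
on the circle $|z|=\rho$.

A fixed point contributes a factor of modulus at most $1+\rho$. A cycle of length $p\ge2$ contributes at most
$$(1+\rho^2)^{p/2}\le(1+\rho)^pe^{-p\rho/4}.$$
Cancelling $1+z$ against one cycle increases that cycle's bound by at most a factor $1+\rho$, since $\sum_{i<p}\rho^i\le(1+\rho)(1+\rho^2)^{p/2}$. As $m\rho\ge k$, Cauchy's estimate gives
$$|\chi_k(\sigma)|\le\rho^{-k}(1+\rho)^{m+1}e^{-\delta k/4}.$$

The number $\binom{m-1}k\rho^k(1+\rho)^{1-m}$ is the largest atom of a binomial law with mean $k$ and variance at most $k$. By Chebyshev's inequality, it is at least $1/(7\sqrt k)$. Since $\chi_k(1)=\binom{m-1}k$, we get
$$|\chi_k(\sigma)|/\chi_k(1)\le28\sqrt k\,e^{-\delta k/4}.$$
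Finally $|\chi_{m-1-k}|=|\chi_k|$, so Lemma 2 and the first claim give
$$\|R_L\|^2\le56\sum_{k>L}\sqrt k\,e^{-\delta k/4}+o(1).\qquad∎$$

The operator $Z_L$ is a linear combination of the operators
$$[\operatorname{sgn}\cdot e_k]=\sum_{|S(\pi)|=k}\partial_\pi^*[\operatorname{sgn}]\partial_\pi,\qquad k\le L.$$
Multiplication by $\operatorname{sgn}$ exchanges the blocks of transposed partitions. Writing $\square$ for the $n\times n$ square, we obtain
$$\operatorname{rank}Z_L\le\sum_{k\le L}(m)_k\sum_{\mu\vdash m-k,\ \mu\subseteq\square}f_\mu^2.\tag{5}$$

**Proof of Theorem B when $m/n^2\to\infty$.** By (5), $Z_L=0$ eventually. Since $b_k\le n^{2k}/k!$, inequality (4) shows that $\operatorname{fix}\gamma/m\to0$ in probability. By (2) and Lemma 2, $\|H_k\|\to0$ for each fixed $k\ge1$. As $H_0=1$, Lemma 3 gives $\|A-1\|\to0$. Hence $\dim\ker A=o(a_m)$. ∎

It suffices to show that every subsequence has a further subsequence along which $a_m^{\rm st}/a_m\to1$. So **from now on we assume $m\le Cn^2$** for a constant $C$.

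## 5. The survival probability

**Lemma 4.** *Fix $j,k\ge0$.*

- *(a) There is $\theta_0>0$ such that $\theta(\mu)\ge\theta_0$ whenever $|\mu|\le m$ and $\ell(\mu)\le n$. Consequently $a_m\le(m)_ka_{m-k}\le\theta_0^{-k}a_m$.*
- *(b) $\phi_k(\lambda^{m-j})-\theta(\lambda^m)^k\to0$ in probability.*
- *(c) $v_k=\mathbb E\,\theta(\lambda^m)^k+o(1)$, and $\mathbb P\big(\theta(\lambda^{m-j})>1-\delta/2\big)\to0$.*
- *(d) $\mathbb P(\lambda^{m-j}\subseteq\square)\to0$. Consequently $\operatorname{rank}Z_L=o(a_m)$ for each $L$.*

*Proof.* (a) Put $h_i=\mu_i+n-i$ for $i\le n$. The hook length formula gives
$$1-\theta(\mu)=\prod_{i=1}^n\frac{h_i}{h_i+1}\le\exp\Big(-\sum_i\frac1{h_i+1}\Big)\le\exp\Big(-\frac{n^2}{m+n^2}\Big).\tag{6}$$
So we may take $\theta_0=1-e^{-1/(C+1)}$. Then $\theta_0^k\le\phi_k\le1$ in (3), and summing (3) over $\mu$ gives the consequence.

Let $M_r$ be the probability measure $f_\mu^2/a_r$ on the partitions of $r$ with at most $n$ rows. By (3) and (a), the law of $\lambda^{m-j}$ lies between two positive constant multiples of $M_{m-j}$.

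(b) For $i\le n$, let $\mu+i$ denote $\mu$ with a box added in row $i$. Let $p_i(\mu)$ be the probability of this step, or $0$ if the step is impossible. Since $a_{r+1}\le(r+1)a_r$,
$$\sum_\mu M_r(\mu)\,p_i(\mu)^2\le\frac{a_{r+1}}{(r+1)^2a_r}\le\frac1{r+1}.\tag{7}$$
By the product formula in (6),
$$|\theta(\mu+i)-\theta(\mu)|\le\frac1{(h_i+1)(h_i+2)}\le\frac1{(n-i+1)(n-i+2)}.$$
These bounds have sum at most $1$. So (7) and Cauchy–Schwarz give
$$\sum_\mu M_r(\mu)\sum_{i\le n}p_i(\mu)\,|\theta(\mu+i)-\theta(\mu)|\le(r+1)^{-1/2}.\tag{8}$$
For $m-j\le r<m$, the probability that $(\lambda^r,\lambda^{r+1})=(\mu,\mu+i)$ is at most $\theta_0^{-j}M_r(\mu)p_i(\mu)$. Hence $\theta(\lambda^{m-j})-\theta(\lambda^m)\to0$ in probability.

Next, we have
$$\phi_k(\mu)=\sum_{i\le n}p_i(\mu)\phi_{k-1}(\mu+i),\qquad\sum_{i\le n}p_i(\mu)=\theta(\mu),\qquad\sum_{\mu+i=\lambda}M_r(\mu)p_i(\mu)\le M_{r+1}(\lambda).$$
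Induction on $k$ using (8) shows that the $M_r$-mean of $|\phi_k-\theta^k|$ is at most $\binom k2(r+1)^{-1/2}$. This proves (b).

(c) The first claim follows from (b) and Lemma 2. Lemma 3 then gives $\limsup\mathbb E\,\theta(\lambda^m)^k\le(1-\delta)^k$ for every $k$. Markov's inequality with $k\to\infty$ proves the second claim for $j=0$, and (b) extends it to every $j$.

(d) If $\mu\subseteq\square$, then its transpose $\mu'$ has at most $n$ rows and the same $M_{m-j}$-mass. Also $1-\theta(\mu')\le p_1(\mu)$. Thus either $\theta(\mu')>1-\delta/2$ or $p_1(\mu)\ge\delta/2$. These events have mass $o(1)$, by (c) and (7) respectively. The claim about $Z_L$ follows from (5) and (a). ∎

## 6. Proof of Theorem B

### Negligible operators

We use an elementary version of convergence in measure for operators (compare [N]). Consider sequences $X$ of linear maps between Euclidean spaces of dimension $O(a_m)$. Let $\omega(X,t)$ be the number of singular values of $X$ greater than $t$, divided by $a_m$.

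- $X$ is *tight* if $\lim_{t\to\infty}\limsup\omega(X,t)=0$.
- $X\approx Y$ means that $\omega(X-Y,t)\to0$ for every $t>0$.
- $X_L\Rightarrow X$ means that $\lim_{L\to\infty}\limsup\omega(X_L-X,t)=0$ for every $t>0$.

We have $\omega(X,t)\le\|X\|^2/t^2$. The standard singular value inequalities bound both $\omega(X+Y,s+t)$ and $\omega(XY,st)$ by $\omega(X,s)+\omega(Y,t)$. These facts give the following rules.

- If $\|X\|=O(1)$, then $X$ is tight. If $\|X\|\to0$ or $\operatorname{rank}X=o(a_m)$, then $X\approx0$.
- Sums and products of tight sequences are tight.
- The relations $\approx$ and $\Rightarrow$ are preserved by sums, adjoints and multiplication by tight sequences.
- If $X_L\Rightarrow X$, $Y_L\Rightarrow Y$ and $X_L\approx Y_L$ for every $L$, then $X\approx Y$.

Splitting the singular values at $t$ gives $|\tau(X)|\le O(t)+\omega(X,t)^{1/2}\|X\|$. Therefore
$$X\approx0\ \text{ and }\ \|X\|=O(1)\quad\text{imply}\quad\tau(X)\to0.\tag{9}$$
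By Lemmas 3 and 4(d), we have $\|A\|=O(1)$ and $A_L\Rightarrow A$.

### Commutation relations

For fixed $k$, put
$$W^{(k)}=\bigoplus_{|S(\pi)|=k}W_{I\setminus S(\pi)},\qquad D_k=(\partial_\pi)_\pi:W_I\to W^{(k)}.$$
Let $\Sigma$ multiply the summand $\pi$ by $\operatorname{sgn}\pi$. Then $D_k^*D_k=[u_k]$ and $D_k^*\Sigma D_k=E_k$. By (1), $\|D_k\|=1$.

If an operator $X$, such as $A$ or $E_l$, is defined for every ground set, let $X^{(k)}$ be the direct sum of its copies on $W^{(k)}$. The pairs $(m-k,n)$ satisfy our hypotheses with $\varepsilon/2$ in place of $\varepsilon$. So, by Lemma 4(a), statements about tightness, $\approx$ and $\Rightarrow$ pass from $X$ to $X^{(k)}$. We write $\theta$ for the operator defined by the function $\theta$ on any of these spaces.

Lemma 1, (3) and Lemma 4(b) give
$$\|D_k\theta-\theta D_k\|^2=\mathbb E\big(\theta(\lambda^m)-\theta(\lambda^{m-k})\big)^2\to0.$$
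Hence
$$D_k\theta\approx\theta D_k,\qquad E_k\theta\approx\theta E_k,\qquad A\theta\approx\theta A.\tag{10}$$

Fix $k$ and $l$, and define $G:W^{(l)}\to W^{(k)}$ by blocks as follows. Suppose that $\pi=\pi_0\pi_1$ and $\pi'=\pi_0\pi_2$, where $\pi_0,\pi_1,\pi_2$ permute pairwise disjoint sets of sizes $j$, $k-j$, $l-j$. Such a decomposition is unique when it exists. In that case put
$$G_{\pi\pi'}=\partial_{\pi_2}^*\,\theta^j\,\partial_{\pi_1}.$$
All other blocks of $G$ are zero.

**Lemma 5.** *$\|D_kD_l^*\|=O(1)$ and $\|D_kD_l^*-G\|\to0$.*

*Proof.* Put $V=\sum_{j\le\min(k,l)}\mathbb E\,\theta(\lambda^m)^j$. We show that both squared norms and the inner product equal $V+o(1)$.

By Lemma 2, (2) and Lemma 4(c),
$$\|D_kD_l^*\|^2=\tau([u_k][u_l])=\sum_{j\le\min(k,l)}v_j+o(1)=V+o(1).$$

For a given $j$, put $r=k+l-j$. There are $(m)_r$ triples $(\pi_0,\pi_1,\pi_2)$ with this $j$. For each of them, Lemma 1 and cyclicity of the trace give
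$$\operatorname{Tr}(G_{\pi\pi'}^*G_{\pi\pi'})=\operatorname{Tr}_{W_{m-r}}(\theta^{2j}\phi_{k-j}\phi_{l-j}),$$
$$\operatorname{Tr}(G_{\pi\pi'}^*\partial_\pi\partial_{\pi'}^*)=\operatorname{Tr}(\theta^j\partial_{\pi_0\pi_1\pi_2}\partial_{\pi_0\pi_1\pi_2}^*)=\operatorname{Tr}_{W_{m-r}}(\theta^j\phi_r).$$
Multiply by $(m)_r/a_m$ and use (3). The results are the expectations of $\theta^{2j}\phi_{k-j}\phi_{l-j}/\phi_r$ and of $\theta^j$, both evaluated at $\lambda^{m-r}$. By Lemma 4(a) and (b), each equals $\mathbb E\,\theta(\lambda^m)^j+o(1)$.

Summing over $j$ gives $\|G\|^2=V+o(1)$ and $\tau(G^*D_kD_l^*)=V+o(1)$. ∎

Let $\Gamma$ act on the summand $\pi$ of $W^{(k)}$ by $\prod_c(1-\theta^{|c|})$, where $c$ runs over the cycles of $\pi$.

**Lemma 6.** *We have $D_kA\approx\Gamma A^{(k)}D_k\approx A^{(k)}\Gamma D_k$. There is a tight $\Gamma'$ with $\Gamma'\Gamma\approx1$.*

*Proof.* By Lemma 5, $D_kE_l=D_kD_l^*\Sigma D_l\approx G\Sigma D_l$. The $\pi$-component of $G\Sigma D_l$ is
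$$\sum_je_j(\pi)\Big(\sum_{\pi_2}\operatorname{sgn}(\pi_2)\,\partial_{\pi_2}^*\theta^j\partial_{\pi_2}\Big)\partial_\pi,$$
where $\pi_2$ runs over the permutations of $(l-j)$-subsets of $I\setminus S(\pi)$. The bracket is $D_{l-j}^*\Sigma\theta^jD_{l-j}$ for the ground set $I\setminus S(\pi)$.

Let $\Sigma_j$ multiply the summand $\pi$ by $e_j(\pi)$. By (10),
$$D_kE_l\approx\sum_{j\le\min(k,l)}\Sigma_j\theta^jE_{l-j}^{(k)}D_k.$$
Since $A_L=\sum_{l\le L}(-1)^l(L+1-l)E_l$, for $L\ge k$ we get
$$D_kA_L\approx\sum_{j=0}^k(-1)^j\Sigma_j\theta^jA_{L-j}^{(k)}D_k.$$
Let $L\to\infty$ and note that $\sum_j(-1)^j\Sigma_j\theta^j=\Gamma$. This proves the first relation. The second follows from (10), since each $\Sigma_j$ commutes with $A^{(k)}$.

Finally, replace $\theta$ by $\min(\theta,1-\delta/2)$ in the definition of $\Gamma$. By Lemma 4(a) and (c), this changes $\Gamma$ by an operator of rank $o(a_m)$. The new operator has an inverse $\Gamma'$ of operator norm at most $(2/\delta)^k$. ∎

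### The kernel of $A$ is small

By tightness and a diagonal argument, pass to a subsequence along which, for every $k\ge0$, the eigenvalue distribution of $A^{(k)}$ converges weakly to a probability measure $\nu_k$ on $[0,\infty)$. For each $k$, choose a positive sequence $\eta_k$ tending to $0$ so slowly that the proportion of eigenvalues in $[0,\eta_k]$ tends to $\nu_k(\{0\})$.

Let $K_k$ be the spectral projection of $A^{(k)}$ for $[0,\eta_k]$. Let $B_k$ be zero on the image of $K_k$, and the inverse of $A^{(k)}$ on its orthogonal complement. Then
$$A^{(k)}K_k=K_kA^{(k)}\approx0,\qquad A^{(k)}B_k=B_kA^{(k)}=1-K_k.$$
The sequence $B_k$ is tight, because $\nu_k((0,1/t])\to0$ as $t\to\infty$. Lemma 6 therefore gives
$$(1-K_k)D_kK_0=B_kA^{(k)}D_kK_0\approx B_k\Gamma'D_kAK_0\approx0,$$
$$K_kD_k(1-K_0)=K_kD_kAB_0\approx K_kA^{(k)}\Gamma D_kB_0\approx0.$$
Hence $D_kK_0\approx K_kD_k$.

Both $D_kK_0D_k^*$ and $K_kD_kD_k^*$ have norm at most $\|D_kD_k^*\|=O(1)$. So (9) gives
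$$\tau(K_0E_k)=\tau(\Sigma D_kK_0D_k^*)=\tau(\Sigma K_kD_kD_k^*)+o(1).$$
The operator $K_k$ is block diagonal, and its block at $\pi$ depends only on the set $S(\pi)$. The diagonal blocks of $D_kD_k^*$ equal $\phi_k$. For $k\ge2$, the signs of the permutations of a given $k$-set sum to zero. So the last trace is exactly zero, and
$$\tau(K_0E_k)\to0\qquad(k\ge2).$$

It follows that $\tau(K_0H_k)=\tau(K_0H_1)+o(1)$ for every fixed $k\ge1$. Also $|\tau(K_0H_k)|\le\|H_k\|\le\|R_{k-1}\|$ for large $m$. Letting $k\to\infty$ and using Lemma 3, we get $\tau(K_0H_1)\to0$. Thus $\tau(K_0H_k)\to0$ for every $k\ge1$, and
$$\tau(K_0A_L)=\tau(K_0)+o(1)\quad\text{for every }L.$$

On the other hand, $0\le\tau(K_0A)\le\eta_0\to0$, and $\tau(K_0Z_L)\to0$ by (9). Since $A_L=A-R_L-Z_L$,
$$\limsup\tau(K_0)\le\limsup\|R_L\|\quad\text{for every }L.$$
By Lemma 3, $\tau(K_0)\to0$. The kernel of $A$ lies in the image of $K_0$, so $a_m^{\rm st}/a_m\to1$. This proves Theorem B, and with it Theorem A. ∎

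## 7. Proof of Theorem C

Suppose that the trace of a word of length $m\ge2$ is indecomposable in $C_{n,d}$, that is, not a sum of products of invariants of positive degree. Some letter occurs $s\ge m/d$ times in this word. We prove
$$5m-1\le4n^2\qquad\text{and}\qquad m+s\le n^2,$$
which give the two parts of the theorem.

List the letters of the word as $X_{i_1},\dots,X_{i_m}$, with $i_1=\dots=i_s$. Choose a linear form $\Lambda$ on $C_{n,d}$ that vanishes on the decomposable invariants but not on the given trace. Put
$$\xi(\sigma)=\Lambda\big(T_\sigma(X_{i_1},\dots,X_{i_m})\big).$$
Then $\xi$ is nonzero, supported on $m$-cycles, and invariant under conjugation by $\mathfrak S_s$. By (I), $\xi\in W_m$. Normalize it so that $\langle\xi,\xi\rangle=1$.

Since $\operatorname{sgn}\cdot\xi=\pm\xi$, only blocks $\lambda\subseteq\square$ occur in $\xi$. This is the classical proof of Razmyslov's bound $m\le n^2$.

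To go further we use, as [G] does, the Jucys–Murphy elements $J_r=\sum_{i<r}(i\,r)$. In the Young basis, $J_r$ acts by the content (column minus row) of the box containing $r$ [OV]. Put $*=m+1$ and $J=J_{m+1}$, and view $\xi$ in $\mathbb R\mathfrak S_{m+1}$. We have
$$J^2=m+\sum_{j\ne k}(j\,{*})(k\,{*}).\tag{11}$$

**The first inequality.** A box added to $\lambda\subseteq\square$ has content in $[-n,n]$. Hence
$$\langle\xi,J^4\xi\rangle\le n^2\langle\xi,J^2\xi\rangle=n^2m.$$

A product $(j\,*)(k\,*)(j'\,*)(k'\,*)$ with $j\ne k$ and $j'\ne k'$ fixes $*$ exactly when $k'=j$. It then equals $(j\,k)(j\,j')$. So the part of $J^4$ lying in $\mathbb R\mathfrak S_m$ is $2m^2-m+3Y$, where $Y$ is the sum of all 3-cycles. With $y=\langle\xi,Y\xi\rangle$, we obtain
$$2m^2-m+3y\le n^2m.\tag{12}$$

Identify the $m$-cycle $(m\;w_1\cdots w_{m-1})$ with the word $w_1\cdots w_{m-1}$. The $m$-cycles obtained from it by multiplying by a 3-cycle are exactly those obtained by exchanging two adjacent nonempty subwords, and each arises once. Thus
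$$y=\sum\xi(puvq)\,\xi(pvuq).$$
Here the sum is over words $p,u,v,q$ with $u,v$ nonempty such that $puvq$ contains each of $1,\dots,m-1$ once.

Now sum over pairs $(u,w)$ with $u$ nonempty such that $uw$ contains each of these letters once:
$$0\le\sum_{u,w}\Big(\sum_{w=pq}\xi(puq)\Big)^2=\binom m2+2y.$$
The square terms give $\binom m2$, the number of nonempty subwords of consecutive letters in a word of length $m-1$. The cross terms give $2y$.

So $y\ge-m(m-1)/4$, and (12) gives $5m-1\le4n^2$.

**The second inequality.** The element $\Omega_r=\prod_{i\le r}(n^2-J_i^2)$ is central in $\mathbb R\mathfrak S_r$. It acts by a positive scalar on the blocks $\lambda\subseteq\square$ and by zero on all others. Choose $\zeta$ in the former blocks with $\Omega_m\zeta=\xi$. Then $\langle\zeta,\xi\rangle>0$, and $\zeta$ is invariant under conjugation by $\mathfrak S_s$.

Put $\psi=\sum_tt\zeta t$, where $t$ runs over $1,(1\,*),\dots,(s\,*)$. This element is invariant under conjugation by all permutations of $\{1,\dots,s,*\}$. Since $\Omega_{m+1}\zeta=(n^2-J^2)\xi$,
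$$0\le\frac{\langle\psi,\Omega_{m+1}\psi\rangle}{s+1}=\sum_t\big\langle t\zeta t,\,(n^2-J^2)\xi\big\rangle.$$
The term $t=1$ equals $(n^2-m)\langle\zeta,\xi\rangle$.

Let $t=(i\,*)$. Then $t\zeta t$ is supported on permutations fixing $i$, and no $m$-cycle $\sigma\in\mathfrak S_m$ fixes $i$. A term $(j\,*)(k\,*)\sigma$ arising from (11) fixes $i$ only when $j=i$ and $k=\sigma(i)$, and it then equals $t\sigma t$. So each of these $s$ terms equals $-\langle\zeta,\xi\rangle$.

Therefore $n^2-m-s\ge0$. ∎
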